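\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[Almost Periodic Operators With Prescribed IDS]{Almost Periodic Jacobi and Schr\"odinger Operators With Prescribed IDS}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We solve the inverse problem for the density of states of limit-periodic Jacobi matrices with continuous positive Lyapunov exponent: the Thouless formula and gap labelling are the only constraints. We also determine, up to dilation, all density of states measures of limit-periodic Schr\"odinger operators, and we show that every bounded one-dimensional Anderson model shares its integrated density of states and its Lyapunov exponent with an almost periodic Jacobi matrix. The underlying construction is explicit and non-perturbative.
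\end{abstract}

\maketitle

\section{Introduction}

We prove a converse of the Thouless formula for almost periodic operators. Given a compactly supported probability measure $\nu$ on $\R$, put
\[
U_\nu(E) = \int \log|E-x| \, d\nu(x).
\]
A \emph{gap} of $\nu$ is a bounded component of $\R \setminus \supp \nu$, and its \emph{label} is the mass of $\nu$ to its left.

\begin{theorem}\label{t.main}
Let $\nu$ be a compactly supported probability measure and let $A>0$. Suppose that $L = U_\nu - \log A$ is continuous and strictly positive on $\R$.
\begin{itemize}
\item[(a)] There is a limit-periodic Jacobi matrix with density of states measure $\nu$ and Lyapunov exponent $L$ if and only if all gap labels of $\nu$ are rational.
\item[(b)] If $\nu$ has finitely many gaps, then, whatever their labels, there is an almost periodic Jacobi matrix with density of states measure $\nu$ and Lyapunov exponent $L$.
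\end{itemize}
In both cases the matrix can be chosen so that each element of its hull has an orthonormal basis of eigenvectors $\{\psi_k\}_{k\in\Z}$, with eigenvalues $\lambda_k$, obeying
\begin{equation}\label{e.sharpdecay}
|\psi_k(n)| \le C_\varepsilon e^{-(L(\lambda_k)-\varepsilon)|n-k|}
\end{equation}
for every $\varepsilon>0$, with $C_\varepsilon$ uniform over the hull.
\end{theorem}

There is no small parameter here. For example, the uniform distribution on $[-1,1]$ occurs for every $A<1/e$, while the Thouless formula excludes $A>1/e$. Likewise, for every $\gamma>0$ there is a uniformly localized limit-periodic Jacobi matrix with exactly the integrated density of states (IDS) of the free Laplacian and with $L=\gamma$ on $[-2,2]$.

If only $\nu$ is prescribed, continuity is not needed, and we obtain a complete characterization, which extends to Schr\"odinger operators. Write $\nu_s$ for the image of $\nu$ under $E \mapsto sE$.

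\begin{theorem}\label{t.schr}
For a compactly supported probability measure $\nu$, the following are equivalent.
\begin{itemize}
\item[(i)] $U_\nu$ is bounded below and all gap labels of $\nu$ are rational.
\item[(ii)] For all large $s$, $\nu_s$ is the density of states measure of a uniformly localized limit-periodic Schr\"odinger operator.
\item[(iii)] For some $s>0$, $\nu_s$ is the density of states measure of a limit-periodic Schr\"odinger operator.
\item[(iv)] $\nu$ is the density of states measure of a limit-periodic Jacobi matrix.
\end{itemize}
\end{theorem}

It follows that the IDS cannot tell randomness from almost periodicity. In particular, Lifshitz tails occur for almost periodic operators.

\begin{coro}\label{c.anderson}
For every Anderson model on $\Z$ with a bounded, non-constant i.i.d.\ potential, there is an almost periodic Jacobi matrix with the same IDS and the same Lyapunov exponent. If the single-site distribution has bounded density and connected support, then at all large couplings this matrix can be taken to be a limit-periodic Schr\"odinger operator.
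\end{coro}

The IDS does not determine the spectral type either. Damanik and Fillman \cite{DF19}, who found limit-periodic Schr\"odinger operators with Lipschitz IDS, suggested that such regularity might force pure point spectrum. It does not.

\begin{theorem}\label{t.twins}
There are two limit-periodic Schr\"odinger operators with the same IDS, which is of class $C^\infty$ on $\R$, such that one is uniformly localized and the other has purely singular continuous spectrum throughout its hull.
\end{theorem}

Finally, there is a non-perturbative counterpart of Theorem~\ref{t.main} for the negative spectrum of continuum Schr\"odinger operators.

\begin{theorem}\label{t.cont}
Let $\nu$ be a probability measure with compact support $\Sigma \subset (-\infty,0)$, continuous $U_\nu$, and rational gap labels. Let $\rho>0$ satisfy
\begin{equation}\label{e.contcond}
\rho \int \log \left| \frac{\sqrt{-E}+\sqrt{-x}}{\sqrt{-E}-\sqrt{-x}} \right| d\nu(x) < \sqrt{-E} \qquad \text{for all } E \in \Sigma .
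\end{equation}
Then there is a real-analytic limit-periodic $V:\R\to\R$ such that $-d^2/dx^2+V$ has spectrum $\Sigma\cup[0,\infty)$, which is pure point on $\Sigma$ and purely absolutely continuous on $(0,\infty)$, and its density of states measure equals $\rho\nu$ on $(-\infty,0)$.
\end{theorem}

The inverse problem for the density of states goes back to Kotani \cite{K85} and Carmona--Kotani \cite{CK87}. In the form given by Hur and Remling \cite{HR12}, every pair $(\nu,A)$ with $U_\nu \ge \log A$ arises from some shift-invariant measure on Jacobi matrices. Almost periodicity is a much more rigid requirement. When $L$ vanishes on the spectrum, it can be achieved for homogeneous spectra \cite{SY97}, but not in general \cite{VY14}. For positive $L$, the closest earlier results are the KAM theorems of Craig \cite{C83} (with a weaker notion of almost periodicity) and P\"oschel \cite{P83}. They prescribe a sequence of eigenvalues obeying a uniform small divisor condition, at large coupling, and P\"oschel's theorem underlies \cite{DF19,DG11}. Limit-periodic examples with a very irregular IDS appear in \cite{GK11}.

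\medskip

We now fix our conventions. A \emph{Jacobi matrix} acts in $\ell^2(\Z)$ by
\[
[J\psi](n) = a(n)\psi(n+1) + a(n-1)\psi(n-1) + b(n)\psi(n),
\]
with $a,b$ real and bounded and $\inf a>0$. It is a \emph{Schr\"odinger operator} if $a\equiv1$. Its \emph{hull} is the norm closure of its translates. We call $J$ \emph{almost periodic} if the hull is compact, and \emph{limit-periodic} if $J$ is a norm limit of periodic Jacobi matrices. It is \emph{uniformly localized} if, for some $C,\gamma>0$, every element of the hull has an orthonormal basis of eigenvectors with $|\psi_k(n)|\le Ce^{-\gamma|n-k|}$.

For almost periodic $J$, the \emph{density of states measure} $\nu$ and the number $A$ are given by
\begin{equation}\label{e.dos}
\int g\,d\nu = \lim_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\langle\delta_n,g(J)\delta_n\rangle,
\qquad
\log A = \lim_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\log a(n),
\end{equation}
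where $g$ is continuous. The IDS is the distribution function of $\nu$. We use three standard facts \cite{CL90,DFZ23,T00}: the spectrum of $J$ is $\supp\nu$; the Lyapunov exponent is nonnegative and equals $U_\nu-\log A$ (the Thouless formula); and if $J$ is limit-periodic, then all gap labels are rational.

\medskip

In Section~\ref{s.2} we turn a sequence of prospective eigenvalues into a Jacobi matrix, provided that certain products of their differences are large. In Section~\ref{s.3} we arrange the quantiles of $\nu$ into a limit-periodic sequence for which these products are governed by $U_\nu$. The results above are then proved in Sections~\ref{s.4}--\ref{s.6}.

\medskip

Three comments are in order.

(1) The algebra in Section~\ref{s.2} is a doubly infinite version of the bidiagonal coordinates of Leite, Saldanha and Tomei \cite{LST08} for finite tridiagonal matrices. Our key observation is that, for a well-ordered spectrum, positivity in the Thouless formula makes their change of basis bounded and local. The ordering is a scrambled van der Corput sequence in the sense of Faure \cite{F81}. P\"oschel's example uses a dyadic sequence of this kind.

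(2) Theorem~\ref{t.main} with $A=1$ is false for discrete Schr\"odinger operators. Let $\nu$ spread mass $\frac45$ uniformly over $[-\frac12,\frac12]$ and mass $\frac15$ uniformly over $[R,R+1]$. For large $R$ we have $U_\nu>0$. Suppose a Schr\"odinger operator $H$ had this density of states. Each $b(n)$ is within $\sqrt2$ of the spectrum and $b$ has the same mean as $\nu$, so $|b(n)|,|b(n+1)|\le2$ for some $n$. The component of $\delta_n$ in the upper band then has norm $O(1/R)$, which gives the contradiction $1=\langle\delta_n,H\delta_{n+1}\rangle\le\frac12+O(1/R)$.

(3) We do not treat the borderline case $\min L=0$, the optimal range of $A$ when $U_\nu$ is discontinuous, or infinitely many gaps with irrational labels.

\section{An Explicit Inverse Spectral Construction}\label{s.2}

Fix $A>0$. A set $I\subset\Z$ is \emph{adjacent to} $k$ if $I=\{k+1,\dots,k+n\}$ or $I=\{k-n,\dots,k-1\}$ for some $n\ge0$. A bounded injective sequence $\lambda:\Z\to\R$ is \emph{separated} if there are $C$ and $\gamma_k\ge\gamma>0$ such that
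\begin{equation}\label{e.sep}
\prod_{i\in I}\frac{A}{|\lambda_k-\lambda_i|}\le Ce^{-\gamma_k|I|}
\qquad\text{for all $k$ and all $I$ adjacent to $k$.}
\end{equation}
A \emph{weight} is a positive sequence $w$ with $\log w$ bounded. We identify it with a diagonal operator. In this section we work in real $\ell^2(\Z)$.

Let $\lambda$ be separated, let $\Lambda$ be multiplication by $\lambda$, and let $B\delta_n=\lambda_n\delta_n+A\delta_{n+1}$. Define lower triangular matrices with unit diagonal by
\[
T_{kj}=\prod_{i=j}^{k-1}\frac{A}{\lambda_k-\lambda_i}\quad(j\le k),
\qquad
T'_{jk}=\prod_{i=k+1}^{j}\frac{A}{\lambda_k-\lambda_i}\quad(j\ge k).
\]
Both are bounded by \eqref{e.sep}, and comparing entries gives $TB=\Lambda T$ and $BT'=T'\Lambda$. So $TT'$ commutes with $\Lambda$. It is therefore diagonal, and hence $TT'=1$. Compression to a finite interval is multiplicative on lower triangular matrices, so $T'T=1$ as well.

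Given a weight $w$, put $M=wT$. This operator is boundedly invertible, and
\begin{equation}\label{e.columns}
\Lambda M\delta_n=\lambda_nM\delta_n+AM\delta_{n+1}.
\end{equation}
We apply the Gram--Schmidt process to its columns. Let $\Pi_n$ be the projection onto $\ell^2(\{j\le n\})$, let $W_n$ be the (closed) range of $M\Pi_n$, and let $P_n$ be the orthogonal projection onto $W_n$. Set
\begin{equation}\label{e.rn}
r_n=r_n(M)=\min\{\|Mx\| : x(n)=1,\ x(j)=0\text{ for }j>n\},
\end{equation}
which is the distance from $M\delta_n$ to $W_{n-1}$, and $\xi_n=r_n^{-1}(1-P_{n-1})M\delta_n$. Note that $\|M^{-1}\|^{-1}\le r_n\le\|M\|$. The $W_n$ have trivial intersection and dense union, so $\{\xi_n\}$ is an orthonormal basis. Let $J(\lambda,w)$ be the matrix of $\Lambda$ in this basis. Translating $(\lambda,w)$ translates $r$ and $J(\lambda,w)$.

\begin{lemma}\label{l.construct}
$J=J(\lambda,w)$ is a Jacobi matrix with
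\begin{equation}\label{e.an}
a(n)=A\,r_{n+1}/r_n .
\end{equation}
It has an orthonormal basis of eigenvectors with $J\psi_k=\lambda_k\psi_k$ and
\begin{equation}\label{e.decay}
|\psi_k(n)|\le C'e^{-\gamma_k|n-k|},
\end{equation}
where $C'$ depends only on $C$, $\gamma$ and $\|\log w\|_\infty$. For continuous $g$,
\begin{equation}\label{e.trace}
\sum_{n=0}^{N-1}\langle\delta_n,g(J)\delta_n\rangle=\sum_{k=0}^{N-1}g(\lambda_k)+O(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e.columns}, $\Lambda W_n\subseteq W_{n+1}$. Since $J$ is symmetric, it is tridiagonal. Modulo $W_n$ we have $\Lambda\xi_n\equiv Ar_n^{-1}M\delta_{n+1}\equiv Ar_n^{-1}r_{n+1}\xi_{n+1}$, which proves \eqref{e.an}.

The eigenvectors are $\psi_k(n)=\xi_n(k)$. The vector $x=M^{-1}\xi_n$ is supported in $\{j\le n\}$. The vector $y=M^*\xi_n$ is supported in $\{j\ge n\}$, because $\xi_n\perp W_{n-1}$. Thus
\[
\xi_n(k)=w_k\sum_{j\le n}T_{kj}\,x(j)=w_k^{-1}\sum_{j\ge n}T'_{jk}\,y(j),
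\]
with $\|x\|\le\|M^{-1}\|$ and $\|y\|\le\|M\|$. Applying \eqref{e.sep} to the first sum if $k\ge n$, and to the second if $k\le n$, we get \eqref{e.decay}.

Finally, $\langle\delta_n,g(J)\delta_n\rangle=\sum_kg(\lambda_k)\psi_k(n)^2$ and $\sum_n\psi_k(n)^2=1$. So the error in \eqref{e.trace} is at most $\sup_k|g(\lambda_k)|$ times the sum of $\psi_k(n)^2$ over the pairs $(k,n)$ with exactly one entry in $[0,N)$. By \eqref{e.decay}, this sum is bounded in $N$.
\end{proof}

\begin{lemma}\label{l.cont}
On any set of pairs $(\lambda,w)$ with common $C,\gamma$ and uniformly bounded $\lambda$ and $\log w$, the numbers $r_n$, $a(n)$, $b(n)$ are continuous with respect to pointwise convergence.
\end{lemma}

\begin{proof}
The entries of $M$ are continuous and decay uniformly away from the diagonal. Hence $M$, $M^*$ and $\Lambda$ are uniformly bounded and strongly continuous. So is $G=\Pi_nM^*M\Pi_n+1-\Pi_n$, which is also uniformly positive definite. Therefore $P_n=M\Pi_nG^{-1}\Pi_nM^*$ is strongly continuous, and $r_n$, $\xi_n$ and $\langle\xi_m,\Lambda\xi_n\rangle$ are continuous.
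\end{proof}

The next lemma, needed only for Theorem~\ref{t.main}(b), allows eigenvalues to trade places. Partition $\Z$ into finite intervals, called blocks, and let $s(k)$ be the left endpoint of the block containing $k$.

\begin{lemma}\label{l.reorder}
Let $\pi$ be a permutation of $\Z$ preserving each block. Suppose that $\lambda$ and $\tilde\lambda=\lambda\circ\pi$ are separated, and that the matrices $M,\tilde M$ built from $(\lambda,w)$, $(\tilde\lambda,\tilde w)$ satisfy $|\tilde M_{k,s(k)}|=|M_{\pi(k),s(k)}|$ for all $k$. Then $J(\tilde\lambda,\tilde w)=J(\lambda,w)$.
\end{lemma}

\begin{proof}
Write $\tilde M_{k,s(k)}=\epsilon_kM_{\pi(k),s(k)}$ with $\epsilon_k=\pm1$, and let $[Qx](k)=\epsilon_kx(\pi(k))$. Then $Q$ is orthogonal and $Q\Lambda=\tilde\Lambda Q$. If $s$ is the left endpoint of a block and $k\ge s$, then
\[
M_{ks}=M_{k,s(k)}\prod_{s\le i<s(k)}\frac{A}{\lambda_k-\lambda_i}.
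\]
The product runs over whole blocks, so $QM\delta_s=\tilde M\delta_s$. By \eqref{e.columns}, the vectors $M\delta_s,\dots,M\delta_{s+j}$ span the same space as $\Lambda^iM\delta_s$, $0\le i\le j$. Hence $QW_n=\tilde W_n$ and $Q\xi_n=\pm\tilde\xi_n$ for all $n$. The two Jacobi matrices have positive off-diagonal entries, so they coincide.
\end{proof}

\section{Shuffling Digits and Estimating Products}\label{s.3}

Our aim in this section is to produce separated sequences with a given distribution. Write $|x|_p=\operatorname{dist}(x,p\Z)$, and put $c_1=1/300$ and $c_0=c_1^2/8$. We start from the classical Fibonacci lattices; compare \cite{Z66}.

\begin{lemma}\label{l.perm}
For every $p\ge10$ there is a permutation $\sigma$ of $\{0,\dots,p-1\}$ such that $|d-d'|_p\,|\sigma(d)-\sigma(d')|_p\ge c_1p$ whenever $d\ne d'$.
\end{lemma}

\begin{proof}
Let $N<N'$ be consecutive Fibonacci numbers with $p\le N<2p$. They are coprime, and $|N'/N-\varphi|<N^{-2}$, where $\varphi$ is the golden ratio. If $x\ge1$ is an integer and $m$ is the integer nearest to $x\varphi$, then
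\[
1\le|m^2-mx-x^2|\le|x\varphi|_1\big(\tfrac12+\sqrt5\,x\big)\le3x\,|x\varphi|_1 .
\]
For $x\le N/2$ this gives $x\,|xN'/N|_1\ge\frac13-\frac14$. Hence $|x|_N|N'x|_N\ge N/12$ for all $x\ne0$ in $\Z/N\Z$.

Let $D\subset\Z/N\Z$ consist of the multiples of $5$ in $[0,N)$. Since $2|D|\le4p/5+2\le p$, there is a $p$-element set $X\subseteq\Z/N\Z$ such that both $X$ and $N'X$ contain $D$. Number each of these two sets in cyclic order, and let $\sigma$ be the permutation induced by $x\mapsto N'x$. Consecutive elements of either set are at most $5$ apart, so each numbering shrinks cyclic distances by a factor of at most $5$. The product in question is thus at least $N/300$.
\end{proof}

Let $p_m=600m$, $q_0=1$ and $q_m=p_1\cdots p_m$. Let $\Omega=\varprojlim\Z/q_m\Z$, a compact group containing $\Z$ as a dense subgroup. For continuous $f$ on $\Omega$, the sequences $n\mapsto f(\omega+n)$ are limit-periodic, and their averages converge uniformly to the Haar integral of $f$. Below, $[x,y]$ denotes the interval with endpoints $x,y$, in either order.

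\begin{prop}\label{p.order}
Let $\nu$ be a compactly supported probability measure with no atoms and with rational gap labels. There is a continuous $f:\Omega\to\supp\nu$ that maps Haar measure to $\nu$ and satisfies
\begin{equation}\label{e.order}
\nu\big([f(\omega),f(\omega+n)]\big)\ge\frac{c_0}{|n|}\qquad\text{for all }\omega\in\Omega,\ n\in\Z\setminus\{0\}.
\end{equation}
\end{prop}

\begin{proof}
Let $\sigma_m$ be given by Lemma~\ref{l.perm} for $p_m$. Define permutations $x_m$ of $\{0,\dots,q_m-1\}$ by $x_0(0)=0$ and
\[
x_m(p_mj+d)=x_{m-1}(j)+q_{m-1}\sigma_m(d),\qquad0\le d<p_m .
\]
Call $j$ the parent of $p_mj+d$. For $\ell\ne\ell'$, put $R=|x_m(\ell)-x_m(\ell')|_{q_m}$. If $|\ell-\ell'|\le c_1p_m/2$, then
\begin{equation}\label{e.near}
R\ge q_{m-1}\Big(\frac{c_1p_m}{|\ell-\ell'|}-1\Big)\ge\frac{c_1q_m}{2|\ell-\ell'|}.
\end{equation}
This covers $|\ell-\ell'|=1$, since $p_m\ge2/c_1$. Next, if $\ell,\ell'$ have the same parent, then $R\ge q_{m-1}$. If their parents differ by one, then reduction modulo $q_{m-1}$ and \eqref{e.near} at level $m-1$ give $R\ge c_1q_{m-1}/2$. Using these two bounds when $|\ell-\ell'|>c_1p_m/2$, and \eqref{e.near} otherwise, we obtain
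\begin{equation}\label{e.far}
|\ell-\ell'|\,R\ge c_1^2q_m/4\qquad\text{if the parents differ by at most one.}
\end{equation}

Let $F(E)=\nu((-\infty,E])$, and let $I_{m,\ell}$ be the closure of the open interval $\{E:\ell<q_mF(E)<\ell+1\}$. It has mass $1/q_m$ and lies in the interval of its parent. We claim that $\max_\ell|I_{m,\ell}|\to0$. Otherwise some nonempty open interval lies in one of the $I_{m,\ell}$ for infinitely many $m$. It is then part of a gap whose label is outside $q_m^{-1}\Z$ for these $m$. This is impossible, since every positive integer divides $q_m$ for large $m$.

Define $\ell_m(\omega)$ by $x_m(\ell_m(\omega))\equiv\omega \pmod{q_m}$. The parent of $\ell_m(\omega)$ is $\ell_{m-1}(\omega)$, so the intervals $I_{m,\ell_m(\omega)}$ shrink to a point $f(\omega)\in\supp\nu$. The function $f$ sends the $q_m$ residue classes modulo $q_m$ into the $q_m$ respective intervals $I_{m,\ell}$. Hence it is continuous and maps Haar measure to $\nu$.

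Now write $\ell_m=\ell_m(\omega)$ and $\ell_m'=\ell_m(\omega+n)$. If $|\ell_m-\ell'_m|\le1$, then by \eqref{e.near} the number $|n|_{q_m}$ is zero or at least $c_1q_m/2$, which fails for large $m$. So there is a least $m\ge1$ with $|\ell_m-\ell_m'|\ge2$. For this $m$, \eqref{e.far} applies with $R\le|n|$, and
\[
|F(f(\omega))-F(f(\omega+n))|\ge\frac{|\ell_m-\ell'_m|-1}{q_m}\ge\frac{|\ell_m-\ell'_m|}{2q_m}\ge\frac{c_1^2}{8|n|}. \qedhere
\]
\end{proof}

\begin{lemma}\label{l.tail}
Let $\nu$ be a compactly supported probability measure without atoms, $c>0$ and $0<d\le\infty$. Suppose $\lambda:\Z\to\supp\nu$ satisfies
\begin{equation}\label{e.spacing}
\nu([\lambda_i,\lambda_j])\ge\frac{c}{|i-j|}\qquad\text{whenever $i\ne j$ and $|\lambda_i-\lambda_j|<d$.}
\end{equation}
Then $\lambda$ is injective, and for $0<\delta<d$ and $I$ adjacent to $k$,
\begin{equation}\label{e.tail}
\sum_{i\in I}\log_+\frac{\delta}{|\lambda_k-\lambda_i|}\le\frac{|I|}{c}\int\log_+\frac{\delta}{|\lambda_k-x|}\,d\nu(x).
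\end{equation}
\end{lemma}

\begin{proof}
Injectivity holds because $\nu$ has no atoms. List the $\lambda_i$, $i\in I$, that lie in $(\lambda_k,\lambda_k+\delta)$ as $y_1<\dots<y_m$, and put $y_0=\lambda_k$. Indices in $I\cup\{k\}$ differ by at most $|I|$, so each $(y_{j-1},y_j)$ has mass at least $c/|I|$. On this interval the integrand is at least its value at $y_j$. Sum over $j$, and argue in the same way to the left of $\lambda_k$.
\end{proof}

A family of sequences in $\supp\nu$ is \emph{uniformly $\nu$-distributed} if, for every continuous $g$, the averages $\frac1n\sum_{i=j+1}^{j+n}g(\lambda_i)$ tend to $\int g\,d\nu$ uniformly in $j$ and over the family.

\begin{coro}\label{c.products}
Suppose $U_\nu$ is continuous, and consider a uniformly $\nu$-distributed family obeying \eqref{e.spacing} with fixed $c,d$. For each $\varepsilon>0$ there is $C$ such that, for all $\lambda$ in the family, all $j\ne k$, and all $I$ adjacent to $k$,
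\begin{align}
\sum_{i\in I}\log|\lambda_k-\lambda_i|&\ge|I|\,(U_\nu(\lambda_k)-\varepsilon)-C,\label{e.products}\\
\log|\lambda_k-\lambda_j|&\ge-\varepsilon|k-j|-C.\label{e.single}
\end{align}
\end{coro}

\begin{proof}
Write $\log|t|=\log\max(|t|,\delta)-\log_+(\delta/|t|)$. As $\delta\downarrow0$, the continuous functions $E\mapsto\int\log\max(|E-x|,\delta)\,d\nu(x)$ decrease to $U_\nu$, and by Dini's theorem they do so uniformly on $\supp\nu$. We can therefore fix $\delta$ so that the right-hand side of \eqref{e.tail} is always at most $\varepsilon|I|/2$. This implies \eqref{e.single}. The functions $\log\max(|E-\cdot|,\delta)$, $E\in\supp\nu$, form a compact subset of $C(\supp\nu)$, so uniform distribution gives
\[
\sum_{i\in I}\log\max(|\lambda_k-\lambda_i|,\delta)\ge|I|\,(U_\nu(\lambda_k)-\varepsilon/2)-C.
\]
Subtracting \eqref{e.tail} yields \eqref{e.products}.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.4}

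We can now combine the two preceding sections. Note that $\nu$ has no atoms, since $U_\nu$ is finite.

\begin{proof}[Proof of Theorem~\ref{t.main}(a)]
Necessity is the gap labelling theorem. For sufficiency, take $f$ from Proposition~\ref{p.order} and let $\lambda_k(\omega)=f(\omega+k)$. These sequences are uniformly $\nu$-distributed and satisfy \eqref{e.spacing} with $c=c_0$ and $d=\infty$. For $0<\varepsilon<\min L$, \eqref{e.products} shows that they are separated, with $\gamma_k=L(\lambda_k)-\varepsilon$ and a constant independent of $\omega$.

Let $J_\omega=J(\lambda(\omega),1)$. Its coefficients at $n$ are those of $J_{\omega+n}$ at $0$, and they are continuous in $\omega$ by Lemma~\ref{l.cont}. So $J_0$ is limit-periodic, with hull $\{J_\omega:\omega\in\Omega\}$. By \eqref{e.trace}, its density of states measure is $\nu$. By \eqref{e.an}, the mean of $\log a$ is $\log A$, so the Lyapunov exponent is $L$. Lastly, \eqref{e.decay} gives \eqref{e.sharpdecay}.
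\end{proof}

For irrational labels we interlace one such sequence for each band. The order of the interlacing jumps as the phase varies, and a suitable weight will compensate for the jumps.

\begin{proof}[Proof of Theorem~\ref{t.main}(b)]
Let $\Sigma_1,\dots,\Sigma_g$ be the components of $\supp\nu$, with masses $\rho_1,\dots,\rho_g$. By part (a) we may assume $g\ge2$. Let $d$ be the length of the shortest gap. Proposition~\ref{p.order}, applied to $\rho_r^{-1}\nu|_{\Sigma_r}$, yields $f_r:\Omega\to\Sigma_r$. Put
\[
Z=\Big\{(t,\omega)\in\R^g\times\Omega^g:\sum_rt_r=0\Big\}.
\]
Given $z=(t,\omega)\in Z$, assign to each \emph{particle} $(r,m)\in\{1,\dots,g\}\times\Z$ the \emph{position} $(m-t_r)/\rho_r$ and the \emph{energy} $f_r(\omega_r+m)$. The function
\[
N_z(y)=\sum_r\lfloor\rho_ry+t_r\rfloor
\]
jumps at $y$ by the number of particles at $y$, and $y-g\le N_z(y)\le y$. An \emph{enumeration} for $z$ gives the particles at each position $y$ the numbers $N_z(y-)+1,\dots,N_z(y)$, in any order. Write $x_k$ and $\lambda_k$ for the position and energy of particle number $k$. Then $x_k$ is nondecreasing and $|x_k-k|\le g$.

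\medskip

\emph{Separation.} Any $n$ consecutive numbers are carried by $\rho_rn+O(1)$ consecutive particles from each band $r$. So the sequences $\lambda$, for all $z$ and all enumerations, are uniformly $\nu$-distributed. If $|\lambda_i-\lambda_j|<d$, the two particles have the form $(r,m),(r,m')$ with $|m-m'|\le|i-j|$. Hence \eqref{e.spacing} holds with $c=c_0\min\rho_r$. As in part (a), all these sequences are separated with $\gamma_k=L(\lambda_k)-\varepsilon$ and a common constant.

\medskip

\emph{The weight.} With $h(s)=\max(1-s,0)$, define
\[
w_k=\prod_{i<k}\Big(\frac{|\lambda_k-\lambda_i|}{A}\Big)^{h(x_k-x_i)} .
\]
Particles from the same band are at least distance $1$ apart. So at most $g-1$ exponents are nonzero, and for those $d\le|\lambda_k-\lambda_i|\le\operatorname{diam}\supp\nu$. Thus $\log w$ is uniformly bounded. Let the blocks be the sets of numbers that share a position. Since $h(0)=1$,
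\[
|M_{k,s(k)}|=\prod_{i\,:\,x_i<x_k}\Big(\frac{|\lambda_k-\lambda_i|}{A}\Big)^{h(x_k-x_i)},
\]
and this depends on the particle but not on the enumeration. By Lemma~\ref{l.reorder}, $J_z=J(\lambda,w)$ depends only on $z$.

\medskip

\emph{Continuity.} Let $z_j\to z$ and choose an enumeration for each $z_j$. Because $|x_k-k|\le g$, each number can go to only finitely many particles, and conversely. Every subsequence thus has a further subsequence along which the enumerations converge pointwise to a bijection. If $y$ is not a position for $z$, then $N_{z_j}(y)=N_z(y)$ for large $j$. So in the limit, $x_k<y$ if and only if $k\le N_z(y)$, which says that the limit is an enumeration for $z$. The corresponding $\lambda$ and $w$ converge pointwise. By Lemma~\ref{l.cont}, the coefficients of $J_z$ are continuous in $z$.

\medskip

\emph{Almost periodicity.} Let $\Gamma=\{(e,-e):e\in\Z^g,\ \sum_re_r=0\}$. Adding an element of $\Gamma$ to $z$ only renames the particles and leaves $N_z$ unchanged. So $J_z$ is defined on the compact abelian group $Z/\Gamma$. Let $e=(1,0,\dots,0)$ and $\alpha=((\rho_1,\dots,\rho_g)-e,\,e)\in Z$. Up to renaming, passing from $z$ to $z+\alpha$ moves every particle one unit to the left and keeps its energy, and $N_{z+\alpha}(y)=N_z(y+1)-1$. Hence all numbers drop by one. The coefficients of $J_z$ at $n$ are therefore those of $J_{z+n\alpha}$ at $0$. It follows that each $J_z$ is almost periodic, with hull contained in $\{J_{z'}:z'\in Z\}$. The remaining claims follow from Lemma~\ref{l.construct} as in part (a).
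\end{proof}

\section{Proof of Theorems~\ref{t.schr} and \ref{t.twins}}\label{s.5}

To obtain a Schr\"odinger operator, we choose the weight so that $r_n$ is constant.

\begin{prop}\label{p.schr}
Let $\nu$ be a probability measure with rational gap labels, supported in an interval of length $D$. If
\[
K:=\sup_{E\in\supp\nu}\int\log\frac{D}{|E-x|}\,d\nu(x)\le c_0\log\frac{D}{100},
\]
then $\nu$ is the density of states measure of a uniformly localized limit-periodic Schr\"odinger operator.
\end{prop}

\begin{proof}
Since $K<\infty$, $\nu$ has no atoms. Take $A=1$ and $\lambda_k=f(\omega+k)$, with $f$ from Proposition~\ref{p.order}. Lemma~\ref{l.tail} with $\delta=D$ gives
\[
\prod_{i\in I}|\lambda_k-\lambda_i|^{-1}\le\big(e^{K/c_0}/D\big)^{|I|}\le100^{-|I|}
\]
for $I$ adjacent to $k$. For $u$ in the closed unit ball of $C(\Omega,\R)$, let $w_k=e^{u(\omega+k)}$ and $T_u=wTw^{-1}$. By \eqref{e.rn},
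\begin{equation}\label{e.rescale}
r_n(wT)=w_n\,r_n(T_u).
\end{equation}
Summing over diagonals and using $e^2/99<1/13$, we find
\[
\|T_u-1\|\le\tfrac1{13},\qquad\|T_u^{-1}\|\le\tfrac{13}{12},\qquad\|T_u-T_v\|\le\tfrac2{13}\|u-v\|_\infty .
\]
So $\frac{12}{13}\le r_0(T_u)\le\frac{14}{13}$, and by \eqref{e.rn} again,
\[
r_0(T_u)\le\|T_uT_v^{-1}\|\,r_0(T_v)\le\big(1+\tfrac16\|u-v\|_\infty\big)\,r_0(T_v).
\]
Define $[\Psi u](\omega)=-\log r_0(T_u)$. This is continuous in $\omega$ by \eqref{e.rescale} and Lemma~\ref{l.cont}, and the estimates above show that $\Psi$ is a contraction of the unit ball. For its fixed point, \eqref{e.rescale} gives $r_0(wT)=1$ for all $\omega$, and by translation $r_n(wT)=1$ for all $n$. By \eqref{e.an}, $J(\lambda,w)$ is a Schr\"odinger operator. Its other properties follow as in the proof of Theorem~\ref{t.main}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.schr}]
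Under (i), $K$ is finite. It does not change when $(\nu,D)$ is replaced by $(\nu_s,sD)$, so Proposition~\ref{p.schr} gives (ii). Trivially (ii) implies (iii), and dividing the operator by $s$ shows that (iii) implies (iv). The Thouless formula and gap labelling lead from (iv) to (i).
\end{proof}

For the next two proofs, note that if $\nu$ has a density bounded by $\beta$, then
\begin{equation}\label{e.Kbound}
K\le\beta\int_{-D}^{D}\log\frac{D}{|t|}\,dt=2\beta D .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c.anderson}]
The spectrum of the Anderson model is the sum of $[-2,2]$ and the single-site support, and thus a finite union of intervals. Its Lyapunov exponent equals $U_\nu$ and is positive and continuous \cite{CL90,FK83}. So Theorem~\ref{t.main}(b) applies with $A=1$. Under the additional assumptions, the spectrum at coupling $s\ge1$ is an interval of length $D$ comparable to $s$, and by the Wegner estimate \cite{W81} the density of $\nu$ is $O(1/s)$. By \eqref{e.Kbound}, $K$ stays bounded as $s\to\infty$, and Proposition~\ref{p.schr} applies.
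\end{proof}

The singular continuous example uses the fact that a slowly varying shift of the potential averages the density of states. This mechanism appears in \cite{SZ96} and, for limit-periodic operators, in \cite{A09}.

\begin{proof}[Proof of Theorem~\ref{t.twins}]
Fix $s\ge2$. Let $\varepsilon_m=2^{-m}s$ and $\phi(t)=4|t|_1-1$, and set
\[
V_m(n)=\sum_{j=1}^m\varepsilon_j\,\phi(n/N_j),\qquad V=\lim_{m\to\infty}V_m,
\]
where the integers $1=N_0\mid N_1\mid N_2\mid\cdots$ are to be chosen. Let $\mu_m$ be the density of states measure for the potential $V_m$, with $V_0=0$. The distribution of $\varepsilon_m\phi$ on $[0,1]$ is the uniform distribution $u_m$ on $[-\varepsilon_m,\varepsilon_m]$. The compactly supported measure $\eta_m=u_{m+1}*u_{m+2}*\cdots$ has a $C^\infty$ density, since its Fourier transform decays faster than any power.

With $N_1,\dots,N_{m-1}$ fixed, we claim that $\mu_m\to\mu_{m-1}*u_m$ weakly as $N_m\to\infty$. Indeed, the $r$-th moment of $\mu_m$ is the average over $n$ of a fixed polynomial in $V_m(n-r),\dots,V_m(n+r)$. On each period of $V_{m-1}$ we may freeze $\varepsilon_m\phi(\cdot/N_m)$ at its initial value, at the cost of an error $O(1/N_m)$. What remains is a Riemann sum for $\int_0^1\int(E+\varepsilon_m\phi(t))^r\,d\mu_{m-1}(E)\,dt$, and the claim follows.

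Consequently, the density of $\mu_m*\eta_m$ tends to that of $\mu_{m-1}*\eta_{m-1}$ in $C^m$. Choose $N_m$ so large that
\[
\|\mu_m*\eta_m-\mu_{m-1}*\eta_{m-1}\|_{C^m}\le2^{-m}/s
\qquad\text{and}\qquad
4sN_{m-1}/N_m\le m^{-N_{m-1}} .
\]
Then the densities of $\mu_m*\eta_m$ converge in every $C^r$. Since $V_m\to V$ uniformly and $\eta_m\to\delta_0$, the limit is the density of states $\nu$ of the limit-periodic potential $V$. So the IDS is $C^\infty$.

The density of $\mu_0*\eta_0$ is bounded by the supremum $1/s$ of that of $u_1$. Hence $\nu$ has density at most $2/s$, and it is supported in $[-2s,2s]$. With $D=4s$, \eqref{e.Kbound} gives $K\le16$. The gap labels are rational because $V$ is limit-periodic. For large $s$, Proposition~\ref{p.schr} thus provides a uniformly localized limit-periodic Schr\"odinger operator with the same IDS.

On the other hand, every $\tilde V$ in the hull of $V$ obeys
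\[
\|\tilde V(\cdot+N_m)-\tilde V\|_\infty\le4sN_m/N_{m+1}\le(m+1)^{-N_m},
\]
which excludes eigenvalues by Gordon's theorem \cite[Theorem~10.3]{CFKS87}. On the spectrum the Lyapunov exponent is at least $\log D-K>0$. This excludes absolutely continuous spectrum for almost every $\tilde V$ by the Ishii--Pastur theorem \cite{CFKS87}, and then for every $\tilde V$, since the absolutely continuous spectrum is constant on the hull \cite{LS99}.
\end{proof}

\section{Proof of Theorem~\ref{t.cont}}\label{s.6}

In the continuum, the soliton formula of Kay and Moses \cite{KM56} takes the place of Section~\ref{s.2}. Limits of such potentials with prescribed negative eigenvalues, though without almost periodicity, were studied in \cite{GKZ92}. The kernel in \eqref{e.contcond} is familiar from the theory of soliton gases \cite{E03}.

Let $Y$ be a finite set of integers. For $k\in Y$ take distinct $\kappa_k>0$ and any $g_k>0$, and put
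\[
e_k(x)=\sqrt{2\kappa_kg_k}\,e^{-\kappa_kx},\qquad G_{jk}=\frac{e_je_k}{\kappa_j+\kappa_k},\qquad\beta_{jk}=\frac{|\kappa_j-\kappa_k|}{\kappa_j+\kappa_k}.
\]
By Cauchy's determinant formula,
\[
\tau(x):=\det(1+G)=\sum_{S\subseteq Y}\pi_x(S),\qquad
\pi_x(S)=\prod_{k\in S}g_ke^{-2\kappa_kx}\prod_{\substack{j,k\in S\\ j<k}}\beta_{jk}^2 .
\]
The potential $V_Y=-2(\log\tau)''$ is reflectionless. Its negative spectrum consists of the eigenvalues $-\kappa_k^2$, and the normalized eigenfunctions are the entries of $\psi=(1+G)^{-1}e$ \cite{KM56}. Since $\frac{d}{dx}(1+G)^{-1}=\psi\psi^{\top}$, Cramer's rule gives
\begin{equation}\label{e.mass}
\int_x^\infty\psi_k^2=1-[(1+G)^{-1}]_{kk}=\frac1{\tau(x)}\sum_{S\ni k}\pi_x(S).
\end{equation}
We also need two facts from \cite{M91,HMR16}. First, $-2\max\kappa_k^2\le V_Y\le0$. Second, a locally uniform limit of such potentials with bounded $\kappa_k$ is reflectionless on $(0,\infty)$, so its spectrum contains $[0,\infty)$ and is purely absolutely continuous on $(0,\infty)$.

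\begin{proof}[Proof of Theorem~\ref{t.cont}]
Let $\lambda_k=f(\omega+k)=-\kappa_k^2$, with $f$ from Proposition~\ref{p.order}, and let $x_k=k/\rho$. We have $\beta_{jk}=|\lambda_j-\lambda_k|/(\kappa_j+\kappa_k)^2$. Apply Corollary~\ref{c.products} to the numerators and uniform distribution to the denominators. As both sides of \eqref{e.contcond} are continuous on $\Sigma$, we obtain $C,\gamma>0$, independent of $\omega$, with
\begin{equation}\label{e.contsep}
e^{-\kappa_k|I|/\rho}\prod_{j\in I}\beta_{jk}^{-1}\le Ce^{-2\gamma|I|},
\qquad
|\kappa_j-\kappa_k|^{-1}\le Ce^{\gamma|j-k|}
\end{equation}
for $I$ adjacent to $k$ and for $j\ne k$, respectively.

Take $Y=\{-N,\dots,N\}$ and $g_k=e^{2\kappa_kx_k}\prod_{j\in Y,\,j>k}\beta_{jk}^{-2}$. Then
\[
\pi_x(S)=\prod_{k\in S}\Big(e^{2\kappa_k(x_k-x)}\prod_{j\in Y\setminus S,\ j>k}\beta_{jk}^{-2}\Big).
\]
Fix $n\in Y$. We expand around $S_n=\{k\in Y:k\ge n\}$. For $k<n$ let $z_k=\kappa_k$ and $I_k=\{k+1,\dots,n-1\}$. For $k\ge n$ let $z_k=-\kappa_k$ and $I_k=\{n,\dots,k-1\}$. Put $v_k=e^{z_k(x_k-x)}\prod_{j\in I_k}\beta_{jk}^{-1}$. For $X\subseteq Y$, the last display and Cauchy's formula give
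\[
\frac{\pi_x(S_n\triangle X)}{\pi_x(S_n)}
=\prod_{k\in X}v_k^2\prod_{\substack{j,k\in X\\ j<k}}\Big(\frac{z_j-z_k}{z_j+z_k}\Big)^2
=\det\Big(\frac{2z_jv_jv_k}{z_j+z_k}\Big)_{j,k\in X}=:\theta_{n,X}(x).
\]
This does not depend on $N$. For complex $x$ with $|x-x_n|\le2/\rho$, the $(j,k)$ entry of the matrix is $O(e^{-\gamma|j-n|-\gamma|k-n|})$ by \eqref{e.contsep}. Bounding the determinant by the product of the $\ell^1$ norms of its rows, we get
\begin{equation}\label{e.theta}
|\theta_{n,X}(x)|\le\prod_{k\in X}C'e^{-\gamma|k-n|}.
\end{equation}
So $\Theta_n=\sum_X\theta_{n,X}$, summed over all finite $X\subset\Z$, converges uniformly in $\omega$ and on this disk. For real $x$ all terms are nonnegative, and $\theta_{n,\emptyset}=1$.

Since $\log\pi_x(S_n)$ is affine in $x$, the potentials $V_Y$ converge locally uniformly as $N\to\infty$ to a real-analytic $V$, which equals $-2(\log\Theta_n)''$ on $|x-x_n|\le1/\rho$. Moreover, for $|y|\le1/\rho$, the value $V(x_n+y)$ is a fixed continuous function of $(\omega+n,y)$. Hence $\sup_{l\in\Z}\|V(\cdot+lq_m/\rho)-V\|_\infty\to0$ as $m\to\infty$, and $V$ is limit-periodic. The claims about positive energies follow from the facts quoted above.

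By \eqref{e.mass} and \eqref{e.theta}, summed over the sets $X\ni k$, we have for $k,n\in Y$
\begin{equation}\label{e.tight}
\begin{aligned}
\int_{x_n}^\infty\psi_k^2&\le C''e^{-\gamma|k-n|}&&\text{if }k<n,\\
\int_{-\infty}^{x_n}\psi_k^2&\le C''e^{-\gamma|k-n|}&&\text{if }k\ge n,
\end{aligned}
\end{equation}
uniformly in $N$. The $\psi_k$ are bounded in $H^2(\R)$ by the eigenvalue equation, so along a subsequence each converges locally uniformly. By \eqref{e.tight} the limits, again called $\psi_k$, are normalized eigenfunctions of $H=-d^2/dx^2+V$, and they obey \eqref{e.tight} for all $n$. Let $h$ be continuous with compact support in $(-\infty,0)$, and let $u\in L^2(\R)$ have compact support. Strong resolvent convergence, together with dominated convergence based on \eqref{e.tight}, shows that
\[
\langle u,h(H)u\rangle=\sum_{k\in\Z}h(\lambda_k)\,|\langle\psi_k,u\rangle|^2 .
\]
So the negative spectrum is pure point and equals $\overline{\{\lambda_k\}}=\Sigma$. Using \eqref{e.tight} once more, the trace of $h(H)$ per unit length is
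\[
\lim_{n\to\infty}\frac1{x_n}\sum_{k\in\Z}h(\lambda_k)\int_0^{x_n}\psi_k^2
=\lim_{n\to\infty}\frac\rho n\sum_{k=0}^{n-1}h(\lambda_k)=\rho\int h\,d\nu . \qedhere
\]
\end{proof}

\end{document}
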